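\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ddc}{dd^c}
\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}

\title{Volume estimates and periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the asymptotic formula stated by Vu for the number of isolated and exotic periodic points. It concerns holomorphic maps of compact K\"ahler manifolds with a simple action on cohomology, and algebraically stable surface maps of small topological degree. The proof uses neither densities of currents, nor Green currents, nor ergodic theory, and it gives an exponentially small relative error. For holomorphic maps it also shows that the exotic points are negligible. We then give a short proof of Vu's theorem on the algebraic entropy of maps of compact complex surfaces.
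\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2010}: 32H50, 37F10, 14C17.

\tableofcontents

\section{Introduction}

The Lefschetz formula counts the periodic points of a complex dynamical system as long as they are isolated. In general, the graph of an iterate meets the diagonal in excess dimension, and one has to decide how much of the Lefschetz number the excess components absorb. Vu \cite{Vu} studied this problem with the densities of currents of Dinh-Sibony \cite{DSdensity}. Our aim is to prove the two main theorems of \cite{Vu} directly, by volume estimates.

Let $X$ be a connected compact complex manifold of dimension $k$ with a Hermitian form $\omega$. Let $f$ be a dominant meromorphic self-map of $X$ with indeterminacy set $I(f)$, and write $\omega_n:=(f^n)^*\omega$. The dynamical degrees and the algebraic entropy of $f$ are
$$d_q:=\limsup_{n\to\infty}\Big(\int_X\omega_n^q\wedge\omega^{k-q}\Big)^{1/n},\qquad h_a(f):=\max_{0\le q\le k}\log d_q .$$
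They do not depend on $\omega$. When $X$ is K\"ahler, the upper limit is a limit, and it equals the spectral radius of $f^*$ on $H^{q,q}(X)$ if $(f^n)^*=(f^*)^n$ on that space for all $n$. A holomorphic map has a \emph{simple action on cohomology} if some $d_p$ is larger than all the other $d_q$, is a simple eigenvalue of $f^*$ on $H^{p,p}(X)$, and is the only eigenvalue of that modulus there. A surface map is \emph{algebraically stable} if $(f^n)^*=(f^*)^n$ on $H^{1,1}(X)$ for all $n$.

Let $\Gamma_n\subset X^2$ be the closure of the graph of $f^n$, let $\Delta$ be the diagonal, and let $P_n$ be the number of isolated points of $\Gamma_n\cap\Delta$, with multiplicity. Denote by $\sigma:\widehat{X^2}\to X^2$ the blowup of $\Delta$, by $\widehat\Delta$ its exceptional divisor, and by $F_a:=\sigma^{-1}(a,a)\simeq\P^{k-1}$ the fibers of $\widehat\Delta$. If $\Gamma_n\ne\Delta$, the strict transform $\widehat\Gamma_n$ defines an effective cycle of pure dimension $k-1$,
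$$Z_n:=\widehat\Gamma_n\cdot\widehat\Delta .$$
As in \cite[Def.~4.2]{Vu}, a non-isolated point $(a,a)$ of $\Gamma_n\cap\Delta$ is \emph{exotic} if $F_a$ is a component of $Z_n$, and its multiplicity is the coefficient of $F_a$. Let $\tilde P_n$ be $P_n$ plus the number of exotic points, with multiplicity. The first result is \cite[Th.~1.1]{Vu}, with a sharper error term.

\begin{theorem}\label{th_main}
Put $d:=e^{h_a(f)}$. There is a constant $0<\theta<d$ such that
$$\tilde P_n=d^n+O(\theta^n)$$
in each of the following cases:

$(i)$ $X$ is K\"ahler, and $f$ is holomorphic with a simple action on cohomology;

$(ii)$ $X$ is a K\"ahler surface, $f$ is algebraically stable, and $d_2<d_1$.

\noindent
In case $(i)$ we also have $P_n=d^n+O(\theta^n)$.
\end{theorem}

The last assertion answers, in case $(i)$, the question of Dinh-Nguy\^en-Truong \cite{DNT} on the growth of $P_n$. The exponential error term appears to be new in this generality. We do not treat equidistribution, nor the extensions to correspondences and to non-K\"ahler manifolds in \cite[Th.~4.6]{Vu}. The closest earlier results are the following.

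$\bullet$ The bound $P_n\le d^n+o(d^n)$ was obtained in \cite{DNV,DNT} from densities and Green currents.

$\bullet$ Luo-Zhou \cite{LZ1} proved that $P_n\sim d^n$ for automorphisms in case $(i)$, together with equidistribution. They combine the above bound with the hyperbolicity of the equilibrium measure and the symbolic codings of Ben Ovadia and Buzzi. In \cite{LZ2} they extend the method to meromorphic maps that satisfy this bound and have a suitable measure of maximal entropy.

$\bullet$ Li \cite{Li} bounds $\tilde P_n$ on projective manifolds by Fulton's intersection theory, and proves that $P_n\sim d^n$ for birational maps of projective surfaces with $d_1>1$.

$\bullet$ The proof of Theorem \ref{th_main} in \cite{Vu} uses densities and Green currents. Its lower bound also relies on \cite[Le.~3.3]{Vu}, which bounds the volume of an irreducible subvariety of a fibration by a uniform constant times the volume of its image times that of its generic fiber. The graphs of $z\mapsto z^N$ in $\P^1\times\P^1$ show that this inequality fails as stated. So the components of $Z_n$ cannot be controlled in that way, and we use no result of \cite{Vu}.

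Here is the idea in case $(i)$. A non-isolated periodic point lies in a large connected set of almost periodic points. Since almost periodic orbits can be shifted cyclically, each piece of such a set may be assumed to be large at time $n/2$. The gap between the dynamical degrees leaves little volume at that time, so these sets are covered by exponentially fewer than $d^n$ Bowen balls. We take the radius of the balls exponentially small. Then $f^n$ is very close, on each of them, to a polynomial map of \emph{bounded} degree, and B\'ezout's theorem shows that each ball contributes $O(1)$. The counting is a weighted form of Gromov's entropy argument \cite{Gromov}. The polynomial approximation is an elementary instance of an idea of Yomdin \cite{Yomdin}.

In case $(ii)$ we show that $\tilde P_n$ differs from the Lefschetz number by $O(1)$: there are finitely many curves of periodic points, and each contributes a bounded amount. This is the plan used for birational maps in \cite{IU,DNT,Li}. Our finiteness argument is a Hodge index version of the recursive inequalities of Xie \cite{Xie}.

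The second result is \cite[Th.~1.2]{Vu}. We write $h_t(f)$ for the topological entropy, defined by separated sets of orbits that avoid $I(f)$.

\begin{theorem}\label{th_surface}
Let $f$ be a dominant meromorphic self-map of a compact complex surface, K\"ahler or not. Then $h_a(f)$ is finite and invariant under bimeromorphic conjugacy, and
$$h_t(f)\le h_a(f),\qquad \limsup_{n\to\infty}\frac1n\log P_n\le h_a(f).$$
\end{theorem}

For this we follow the Hodge index proof of the submultiplicativity of degrees on K\"ahler surfaces (see \cite{BFJ}), with Buchdahl's inequality \cite{Buchdahl} in place of the Hodge index theorem.

Sections \ref{sec_diag} and \ref{sec_vol} contain general facts on intersections and volumes. Case $(i)$ of Theorem \ref{th_main} is proved in Section \ref{sec_holo}. Case $(ii)$ and Theorem \ref{th_surface} are proved in Section \ref{sec_surf}.

\section{Intersection with the diagonal}\label{sec_diag}

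We normalize $\ddc=\frac i\pi\partial\overline\partial$, and identify forms on $X^2$ with their pull-backs by $\sigma$. Put $\alpha:=\omega(x)+\omega(y)$ on $X^2$. Choose a Hermitian metric on $\mathcal O(\widehat\Delta)$ whose Chern form $\Theta$ is negative along the fibers $F_a$. After replacing $\omega$ by a large multiple, we have
$$\widehat\omega:=\alpha-\Theta>0,\qquad \int_{F_a}\widehat\omega^{k-1}=1 .$$
Let $u$ be the logarithm of the norm of the canonical section of $\mathcal O(\widehat\Delta)$, so that $\ddc u=[\widehat\Delta]-\Theta$. The function $e^u$ is comparable to $\dist(x,y)$. Adding a constant to $u$, we assume that $e^{u}\ge\dist(x,y)$.

Fix a finite family of relatively compact charts and $c_0>0$ such that every ball of radius $c_0$ lies in one of them. For $a\in X$, let $\phi_a$ be such a chart on $B(a,c_0)$, translated so that $\phi_a(a)=0$. These charts are uniformly bi-Lipschitz. On $B(a,c_0)^2$ we put
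$$z:=\phi_a(y)-\phi_a(x).$$
Then $u-\log|z|$ is smooth on the blowup, uniformly in $a$.

In this section $\Gamma\neq\Delta$ is an irreducible analytic subset of dimension $k$ of $X^2$, and $Z:=\widehat\Gamma\cdot\widehat\Delta$. The first lemma is classical, see \cite[Ch.~6 and 7]{Fulton}.

\begin{lemma}\label{le_excess}
$(i)$ If $(a,a)$ is an isolated point of $\Gamma\cap\Delta$ of multiplicity $\nu$, then the part of $Z$ above it is $\nu F_a$.

$(ii)$ There is a smooth closed form $\gamma$ on $\widehat\Delta$, independent of $\Gamma$, such that
$$\int_{F_a}\gamma=1\ \text{ for all } a,\qquad \{\Gamma\}\cdot\{\Delta\}=\int_Z\gamma .$$
\end{lemma}

\begin{proof}
$(i)$ Near $(a,a)$, the map $z$ makes $\Gamma$ a branched covering of degree $\nu$ of a ball of $\C^k$. It lifts to a proper map of degree $\nu$ from $\widehat\Gamma$ to the blowup of this ball at $0$. The exceptional divisor pulls back to $Z$, and $F_a$ is mapped isomorphically onto it. The projection formula gives the assertion.

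$(ii)$ Let $\iota$ be the inclusion of $\widehat\Delta$. The class $\sigma^*\{\Delta\}$ vanishes outside $\widehat\Delta$, so it equals $\iota_*\{\gamma\}$ for some closed form $\gamma$, by the Thom isomorphism. Pushing forward by $\sigma$ gives $\{\Delta\}=(\int_{F_a}\gamma)\{\Delta\}$, and $\{\Delta\}\ne0$. Finally,
$\{\Gamma\}\cdot\{\Delta\}=\{\widehat\Gamma\}\cdot\iota_*\{\gamma\}=\int_Z\gamma$.
\end{proof}

The next lemma bounds the mass of $Z$ by a volume in the tube $T_r:=\{\dist(x,y)<r\}$.

\begin{lemma}\label{le_tube}
Assume that $\omega$ is K\"ahler. For $0<r<1$ there is a smooth semipositive $(1,1)$-form $\alpha_r$ on $X^2$ with the following properties.

$(i)$ On $T_r\cap B(a,c_0)^2$ we have $\alpha_r\lesssim\alpha+r^{-2}\ddc|z|^2$, uniformly in $r$ and $a$.

$(ii)$ If $V$ is open and closed in $\Gamma\cap T_r$, then
$$\int_{Z\cap\sigma^{-1}(V)}\widehat\omega^{k-1}\le\int_V\alpha_r^k .$$
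\end{lemma}

\begin{proof}
Fix a smooth convex function $\kappa$ which is constant for $t\le-2$ and equal to $t$ for $t\ge-1$. The function $u_r:=\log r+\kappa(u-\log r)$ is smooth on $X^2$. Put
$$\alpha_r:=\alpha+\ddc u_r=(1-\kappa')\,\alpha+\kappa'\,\widehat\omega+\kappa''\,du\wedge d^cu\ \ge0 .$$
At the points of $T_r$ where $\kappa'\ne0$, the norm $|z|$ is comparable to $r$. The local coordinates $(x,z_i,z_j/z_i)$ of the blowup, where $|z_i|$ is maximal, have differentials $O(|dx|+|dz|/|z|)$, and so does $u$. This gives $(i)$.

We have $\alpha_r-\widehat\omega=[\widehat\Delta]+\ddc(u_r-u)$, and $u_r-u$ vanishes outside $T_{r/e}$. So $u_r-u$ has compact support in $\widehat V:=\widehat\Gamma\cap\sigma^{-1}(V)$. Multiply by the closed form $R:=\sum_{i=0}^{k-1}\alpha_r^i\wedge\widehat\omega^{k-1-i}$ and integrate on $\widehat V$. The formulas of Poincar\'e-Lelong and Stokes give
$$\int_{\widehat V}(\alpha_r^k-\widehat\omega^k)=\int_{Z\cap\widehat V}R .$$
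Since $\widehat\omega^k\ge0$ and $R\ge\widehat\omega^{k-1}$, we obtain $(ii)$.
\end{proof}

\section{Volumes of graphs}\label{sec_vol}

We begin with Gromov's estimate \cite{Gromov}, with weights. It does not require $\omega$ to be closed.

\begin{lemma}\label{le_gromov}
Let $K_0,\ldots,K_n\ge1$ and $0<\rho\le1$. Let $S$ be a set of points whose orbits avoid $I(f)$. Assume that
$\max_{0\le j\le n}K_j\dist(f^j(x),f^j(y))\ge\rho$ for all distinct $x,y\in S$. Then
$$\#S\le C\rho^{-2k}\int_X\Big(\sum_{j=0}^nK_j^2\,\omega_j\Big)^k,$$
where $C$ depends only on $(X,\omega)$.
\end{lemma}

\begin{proof}
The closure $G\subset X^{n+1}$ of the set of orbits $(x,f(x),\ldots,f^n(x))$ is analytic of pure dimension $k$. The integral is $k!$ times its volume for the metric $\sum K_j^2\omega(x_j)$. Around the orbit of $x\in S$, use the coordinates $(K_j\phi_{f^j(x)})_{0\le j\le n}$ and take the Euclidean ball of radius $c\rho$. If $c$ is small, depending only on $(X,\omega)$, these balls are well defined and pairwise disjoint, and on each of them the metric is uniformly comparable to the Euclidean one. By Lelong's inequality, the Euclidean volume of $G$ in each ball is at least $\pi^k(c\rho)^{2k}/k!$, whatever the ambient dimension is.
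\end{proof}

Assume now that we are in one of the two cases of Theorem \ref{th_main}. In case $(ii)$ put $p:=1$. We use there the theorem of Diller-Favre that $d_1$ is a simple eigenvalue of $f^*$ on $H^{1,1}(X)$ and that the other eigenvalues have modulus at most $\sqrt{d_2}$, see \cite[Sec.~5]{DF} and \cite[Sec.~1]{DDG}. In both cases $p\geq1$ and $d=d_p>1$, so $\Gamma_n\ne\Delta$. We can fix $1\le\delta<d$ such that
\begin{equation}\label{eq_gap}
\|(f^n)^*\|_{H^{p,p}}\lesssim d^n,\qquad \|(f^n)^*\|_{H^{q,q}}\lesssim\delta^n\quad\text{for } q\ne p,
\end{equation}
and such that the trace of $(f^n)^*$ on $H^{p,p}(X)$ is $d^n+O(\delta^n)$. From here on, implicit constants do not depend on $n$.

\begin{lemma}\label{le_lefschetz}
The Lefschetz number $L_n:=\{\Gamma_n\}\cdot\{\Delta\}$ equals $d^n+O((d\delta)^{n/2})$.
\end{lemma}

\begin{proof}
The number $L_n$ is the alternating sum of the traces of $(f^n)^*$ on the spaces $H^{q,q'}(X)$. It remains to bound the terms with $q\ne q'$, which we do as in \cite{Dinh}. For smooth forms $\varphi,\psi$ of bidegrees $(q,q')$ and $(k-q,k-q')$, we have pointwise
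$$|(f^n)^*\varphi\wedge\psi|\lesssim\|{\textstyle\bigwedge}^qDf^n\|\,\|{\textstyle\bigwedge}^{q'}Df^n\|\,\omega^k,\qquad \|{\textstyle\bigwedge}^qDf^n\|^2\omega^k\lesssim\omega_n^q\wedge\omega^{k-q}.$$
By the Cauchy-Schwarz inequality and \eqref{eq_gap}, the norm of $(f^n)^*$ on $H^{q,q'}(X)$ is $O((d\delta)^{n/2})$.
\end{proof}

\section{Number of periodic points of holomorphic maps}\label{sec_holo}

In this section we are in case $(i)$, with $\omega$ K\"ahler. Let $A\ge2$ be a Lipschitz constant of $f$. Fix once and for all an integer $N\ge2$ such that
\begin{equation}\label{eq_N}
A^{4k/N}<(d/\delta)^{1/(4k)} .
\end{equation}
For $n$ large, put
$$l:=\lfloor n/2\rfloor,\quad m:=\lceil n/N\rceil,\quad \rho:=A^{-2m},\quad r:=A^{-3n},\quad K:=\big\lceil(d/\delta)^{n/(4k)}\big\rceil .$$
Let $\dist_n(x,y):=\max_{0\le j\le n}\dist(f^j(x),f^j(y))$ be the Bowen distance, and denote its open balls by $B_n(a,\cdot)$. Consider the open set of almost periodic points
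$$U:=\{x\in X:\ \dist(x,f^n(x))<r\}.$$
Let $W$ be the union of the connected components of $U$ that contain a non-isolated fixed point of $f^n$.

We first show that the weight $K$ at time $l$ costs nothing in Lemma \ref{le_gromov}.

\begin{lemma}\label{le_middle}
We have $\displaystyle\int_X\Big(K^2\omega_l+\sum_{j=0}^n\omega_j\Big)^k\lesssim n^kd^n$.
\end{lemma}

\begin{proof}
Let $0=j_0\le j_1\le\cdots\le j_k\le n$. Then
$$\omega_{j_1}\wedge\cdots\wedge\omega_{j_k}=(f^{j_1})^*\Big(\omega\wedge(f^{j_2-j_1})^*\big(\omega\wedge\cdots\wedge(f^{j_k-j_{k-1}})^*\omega\big)\Big).$$
Here $(f^{j_i-j_{i-1}})^*$ acts on $H^{q,q}(X)$ with $q=k-i+1$, so $q=p$ for exactly one index $i$. Put $s:=j_i-j_{i-1}$ for that index. By \eqref{eq_gap}, the integral of the above form is $O(d^s\delta^{n-s})$, which is always $O(d^n)$. If $l$ is one of $j_1,\ldots,j_k$, then $s\le(n+1)/2$ and the integral is $O((d\delta)^{n/2})$. Expand the $k$-th power and use $K^{2k}\lesssim(d/\delta)^{n/2}$.
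\end{proof}

\begin{lemma}\label{le_cover}
The set $W$ is covered by $O(n^{k+1}\rho^{-2k}d^n/K)$ balls $B_n(a,3\rho)$ with $a\in W$.
\end{lemma}

\begin{proof}
Let $S$ be a maximal subset of $W$ whose points are at mutual distance $\dist_n\ge3\rho$. The balls $B_n(a,3\rho)$ with $a\in S$ cover $W$, and we have to bound $\#S$.

For $y\in U$ and $0\le j\le n$ we have
\begin{equation}\label{eq_shift}
\dist(f^{j+n}(y),f^j(y))\le A^nr\le\rho/4 .
\end{equation}
If $0\le t\le n$, the interval $[t,t+n]$ contains $j$ or $j+n$. Hence
\begin{equation}\label{eq_shift2}
\dist_n(f^t(y),f^t(y'))\ge\dist_n(y,y')-\rho/2\qquad\text{for } y,y'\in U .
\end{equation}

Each component of $W$ contains a compact analytic set of positive dimension, so it lies in no ball of radius $c_0$. Thus each $a\in S$ is the origin of a path in $W$ which leaves $B_n(a,\rho)$. Stop this path at the first point $a'$ with $\dist_n(a,a')=\rho$, and call it $\ell_a$. Choose $0\le j\le n$ with $\dist(f^j(a),f^j(a'))=\rho$, and then $0\le t\le n$ with $t+l\in\{j,j+n\}$. By \eqref{eq_shift},
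$$\dist(f^{t+l}(a),f^{t+l}(a'))\ge\rho/2 .$$
By continuity, there are points $y_{a,1},\ldots,y_{a,K}$ on $\ell_a$ such that
$$\dist(f^{t+l}(a),f^{t+l}(y_{a,i}))=\frac{i\rho}{2K}\,\cdot$$

Let $S_t$ be the set of $a\in S$ for which we chose the value $t$. Consider the points $f^t(y_{a,i})$ with $a\in S_t$ and $1\le i\le K$. Two of them with the same $a$ are at distance at least $\rho/(2K)$ at time $l$. Two of them with different $a$ satisfy $\dist_n\ge\rho/2$, by \eqref{eq_shift2} and because distinct paths $\ell_a$ are at distance $\dist_n\ge\rho$. So Lemma \ref{le_gromov} applies to these $K\,\#S_t$ points, with $\rho/2$ in place of $\rho$, the weight $K$ at time $l$, and the weight $1$ at other times. With Lemma \ref{le_middle}, it gives $K\,\#S_t\lesssim\rho^{-2k}n^kd^n$. Summing over $t$ ends the proof.
\end{proof}

We identify $X$ with $\Gamma_n$, and write again $\alpha_r$ for the pull-back of $\alpha_r$ by $(\id,f^n)$.

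\begin{lemma}\label{le_ball}
We have $\displaystyle\int_{U\cap B_n(a,3\rho)}\alpha_r^k\lesssim1$, uniformly in $a\in U$.
\end{lemma}

\begin{proof}
Choose integers $0=t_0\le\cdots\le t_N=n$ with $t_{i+1}-t_i\le m$. Put $\psi_i:=\phi_{f^{t_i}(a)}$ for $i<N$, and $\psi_N:=\phi_a$. Recall that $f^n(a)$ is within $r$ of $a$. For a small constant $c>0$, the maps
$$g_i:=\psi_{i+1}\circ f^{t_{i+1}-t_i}\circ\psi_i^{-1}\qquad(0\le i<N)$$
are holomorphic and uniformly bounded on $\{|w|<cA^{-m}\}$, with Lipschitz constant $O(A^m)$. Let $Q_i$ be the Taylor polynomial of $g_i$ at $0$ of degree $10N$. By Cauchy's estimates,
\begin{equation}\label{eq_taylor}
|g_i(w)-Q_i(w)|\lesssim(A^m\rho)^{10N}\le A^{-10n}\qquad\text{for } |w|\lesssim\rho .
\end{equation}

Let $x\in B_n(a,4\rho)$ and $w_i:=\psi_i(f^{t_i}(x))$. Then $|w_i|\lesssim\rho$ and $w_{i+1}=g_i(w_i)$. Define $w_0':=w_0$ and $w'_{i+1}:=Q_i(w'_i)$. We have
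$$|w'_{i+1}-w_{i+1}|\le|Q_i(w'_i)-g_i(w'_i)|+|g_i(w'_i)-g_i(w_i)| .$$
By induction on $i\le N$, \eqref{eq_taylor} gives $|w'_i-w_i|\lesssim A^{im-10n}$. This bound is much smaller than $\rho$, so \eqref{eq_taylor} applies at each step. Therefore the maps
$$g:=\phi_a\circ f^n\circ\phi_a^{-1}\qquad\text{and}\qquad Q:=Q_{N-1}\circ\cdots\circ Q_0$$
differ by $O(A^{-9n})$ on $\phi_a(B_n(a,4\rho))$. This set contains a ball of radius $\gtrsim A^{-n}\rho\gtrsim A^{-2n}$ around each point of $\phi_a(B_n(a,3\rho))$. On the latter set, Cauchy's estimates then show that $Dg-DQ=O(A^{-7n})=o(r)$.

Consider the maps with values in $\C^{2k}$
$$H(w):=\Big(w,\frac{g(w)-w}r\Big),\qquad H'(w):=\Big(w,\frac{Q(w)-w}r\Big).$$
On $\phi_a(U\cap B_n(a,3\rho))$, the map $H$ is uniformly bounded, and $|H-H'|$ and $\|DH-DH'\|$ are at most $1$. Hence $H'$ is uniformly bounded there, and $|DH\cdot v|\le2|DH'\cdot v|$ for every vector $v$. With Lemma \ref{le_tube}$(i)$, we get on this set
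$$\alpha_r\lesssim\ddc|H|^2\lesssim\ddc|H'|^2\lesssim\tfrac12\ddc\log(1+|H'|^2).$$
The last form is the pull-back by $H'$ of the Fubini-Study form. So the integral of its $k$-th power over $\C^k$ is the degree of the algebraic set $H'(\C^k)$. As $H'$ is polynomial of degree at most $(10N)^N$, B\'ezout's theorem bounds this integral by $(10N)^{Nk}$, which does not depend on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main} in case $(i)$]
Let $Z'_n$ be the part of $Z_n$ lying above the non-isolated fixed points of $f^n$, and put $M_n:=\int_{Z'_n}\widehat\omega^{k-1}$. By Lemma \ref{le_excess} and the definition of $\tilde P_n$,
$$|L_n-P_n|=\Big|\int_{Z'_n}\gamma\Big|\lesssim M_n,\qquad 0\le\tilde P_n-P_n\le M_n .$$
The graph of $f^n$ over $W$ is open and closed in $\Gamma_n\cap T_r$, and $Z'_n$ lies above it. Lemmas \ref{le_tube}$(ii)$, \ref{le_cover} and \ref{le_ball} give
$$M_n\le\int_W\alpha_r^k\lesssim n^{k+1}\rho^{-2k}\,\frac{d^n}K\lesssim n^{k+1}d^n\Big(A^{4k/N}(\delta/d)^{1/(4k)}\Big)^n .$$
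By \eqref{eq_N}, this is $O(\theta^n)$ for some $\theta<d$. We conclude with Lemma \ref{le_lefschetz}, increasing $\theta$ if necessary.
\end{proof}

\section{Meromorphic maps of surfaces}\label{sec_surf}

In this section $k=2$. Put $D_n:=\int_X\omega_n\wedge\omega$. The number $d_2$ is the topological degree of $f$, so
\begin{equation}\label{eq_mixed}
\int_X\omega_i\wedge\omega_j=d_2^{\,i}\,D_{j-i}\qquad\text{for } 0\le i\le j .
\end{equation}

We first consider case $(ii)$ of Theorem \ref{th_main}, with $\omega$ K\"ahler. We use the standard fact that an algebraically stable map sends no curve into $I(f)$: if $C$ is an irreducible curve and $j\ge1$, then $f^j(C\setminus I(f^j))\not\subset I(f)$, see \cite[Sec.~1]{DF} and \cite[Sec.~1]{DDG}.

Call an irreducible curve $C$ \emph{pointwise periodic} if $f^n=\id$ on $C\setminus I(f^n)$ for some $n\ge1$. By the above fact, the orbit of a general point of such a curve avoids $I(f)$. Hence $f$ maps $C$ bimeromorphically onto a pointwise periodic curve, and these curves fall into finite cycles under $f$. Since $I(f^n)$ is finite, every component of $Z_n$ is either a fiber $F_a$ or projects onto a pointwise periodic curve.

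\begin{lemma}\label{le_finite}
There are only finitely many pointwise periodic curves.
\end{lemma}

\begin{proof}
Since $D_m^{1/m}\to d_1>d_2$, we can fix $m$ such that $D_{2m}>2(1+t)D_m$, where $t:=d_2^m$. Let $\tau_0:Y\to X$ be a composition of point blowups such that $\tau_i:=f^{im}\circ\tau_0$ is holomorphic for $i=1,2$. The surface $Y$ is K\"ahler. Put $a_i:=\tau_i^*\{\omega\}$ and
$$b:=t\,a_0-(1+t)\,a_1+a_2 .$$
By \eqref{eq_mixed} and $a_i^2\ge0$, we have $b^2\ge2t\big(D_{2m}-2(1+t)D_m\big)>0$. By the Hodge index theorem, the intersection form is negative definite on $b^\perp\subset H^{1,1}(Y,\mathbb R)$.

To a cycle of pointwise periodic curves, associate the sum $G$ of their strict transforms in $Y$. For $i=0,1,2$, the divisor $(\tau_i)_*G$ is the sum of the curves of the cycle. So $a_i\cdot G$ does not depend on $i$, and $\{G\}\in b^\perp$.

The classes of these divisors are linearly independent. Indeed, a nontrivial relation would give two effective $\mathbb R$-divisors, not both zero and without common component, with the same class $e\in b^\perp$. Then $e^2\ge0$, so $e=0$, which is impossible on a K\"ahler surface. Hence there are at most $h^{1,1}(Y)$ cycles.
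\end{proof}

The next computation is a form of the stability of indices under iteration, see \cite{IU,Li}.

\begin{lemma}\label{le_stable}
Let $C$ be pointwise periodic. As $n$ varies, the part of $Z_n$ formed by the components that project onto $C$ takes at most two nonzero values.
\end{lemma}

\begin{proof}
Let $q\geq 1$ be minimal such that $g:=f^q$ is the identity on $C$. Only the iterates $g^j$ have to be considered. Near a general point of $C$, take coordinates with $C=\{x_2=0\}$ and write
$$g-\id=x_2^\mu\,v,\qquad x_2\circ g=\lambda(x_1)\,x_2+O(x_2^2),$$
where $\mu\ge1$ and $v$ is holomorphic with values in $\C^2$ and not identically zero on $C$. Where $v\ne0$, the strict transform of the graph of $g$ is parametrized by $x\mapsto(x,g(x),[v(x)])$, and $\widehat\Delta$ cuts on it the divisor of $x_2^\mu$. So the cycle attached to $g$ and $C$ is $\mu$ times the irreducible curve containing the arc $x_1\mapsto[v(x_1,0)]$. Now
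$$g^j-\id=\sum_{i=0}^{j-1}(x_2^\mu v)\circ g^i=x_2^\mu\Big(\sum_{i=0}^{j-1}\lambda^{i\mu}\Big)v+O(x_2^{\mu+1}).$$
If the sum in parentheses is not identically zero, then $g^j$ gives the same cycle as $g$. Otherwise $\lambda\not\equiv1$, which forces $\mu=1$, and $\lambda$ is a constant root of unity whose order $e$ divides $j$. The map $g^e$ has $\lambda\equiv1$. By the first case applied to $g^e$, the map $g^j$ gives the same cycle as $g^e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main} in case $(ii)$]
By Lemma \ref{le_excess}, $L_n-\tilde P_n$ is the integral of $\gamma$ over the part of $Z_n$ formed by the components that are not fibers. By Lemmas \ref{le_finite} and \ref{le_stable}, this cycle takes finitely many values. Thus $\tilde P_n=L_n+O(1)$, and Lemma \ref{le_lefschetz} gives the result.
\end{proof}

We now drop the K\"ahler assumption. By Gauduchon \cite{Gauduchon}, every compact complex surface carries a Hermitian form $\omega$ with $\ddc\omega=0$. We fix one on each surface. For a dominant meromorphic map $g$ from $(X,\omega)$ to $(X',\omega')$, put $\deg g:=\int_Xg^*\omega'\wedge\omega$.

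\begin{lemma}\label{le_submult}
Let $g:X\dashrightarrow X'$ and $g':X'\dashrightarrow X''$ be dominant meromorphic maps between compact complex surfaces. Then
$$\deg(g'\circ g)\int_{X'}\omega'^2\le2\deg g\,\deg g' .$$
\end{lemma}

\begin{proof}
Let $Y\to X$ be a composition of point blowups on which $g$ and $g'\circ g$ become holomorphic. For smooth real $\ddc$-closed $(1,1)$-forms on $Y$, put $a\cdot b:=\int_Ya\wedge b$.

We recall Buchdahl's argument \cite{Buchdahl} that $a\cdot\omega_Y=0$ implies $a\cdot a\le0$. The operator $v\mapsto\ddc v\wedge\omega_Y$ is elliptic of index $0$, and its kernel consists of the constants by the maximum principle. Since $\ddc\omega_Y=0$, its image is therefore the space of $4$-forms of integral $0$. So we can choose $v$ with $(a+\ddc v)\wedge\omega_Y=0$, and then $a\cdot a=\int_Y(a+\ddc v)^2\le0$.

It follows that the pairing is positive definite on no plane. Hence it is negative semidefinite on $c^\perp$ whenever $c\cdot c>0$. Take for $a,c,b$ the pull-backs to $Y$ of $\omega,\omega',\omega''$ respectively, and let $a^\perp,b^\perp$ be the orthogonal projections of $a,b$ to $c^\perp$. As $a\cdot a\ge0$, we have $-a^\perp\cdot a^\perp\le(a\cdot c)^2/(c\cdot c)$, and similarly for $b$. The Cauchy-Schwarz inequality on $c^\perp$ gives
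$$a\cdot b=\frac{(a\cdot c)(b\cdot c)}{c\cdot c}+a^\perp\cdot b^\perp\le2\,\frac{(a\cdot c)(b\cdot c)}{c\cdot c}\,\cdot$$
This is the desired inequality, because $a\cdot b=\deg(g'\circ g)$, $a\cdot c=\deg g$, and $(b\cdot c)/(c\cdot c)=\deg g'/\int_{X'}\omega'^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_surface}]
By Lemma \ref{le_submult}, $D_n=\deg f^n$ grows at most exponentially, and a bimeromorphic conjugacy changes it by a factor bounded above and below. So $d_1$ is finite and invariant. The same holds for $d_0=1$ and for the topological degree $d_2$, hence for $h_a(f)$.

Fix $\Lambda>e^{h_a(f)}$. By \eqref{eq_mixed}, $\int_X\omega_i\wedge\omega_j\lesssim\Lambda^n$ for $0\le i,j\le n$. Lemma \ref{le_gromov}, with all weights equal to $1$, bounds the number of $(n,\rho)$-separated orbits by $O(\rho^{-4}n^2\Lambda^n)$. Thus $h_t(f)\le\log\Lambda$.

If $f^n=\id$, then $P_n=0$. Otherwise we use Lemma \ref{le_excess}$(i)$ and the Poincar\'e-Lelong formula. Since $\alpha+\widehat\omega$ is $\ddc$-closed and $\Theta=\alpha-\widehat\omega$, we get
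$$P_n\le\int_{Z_n}(\alpha+\widehat\omega)=\int_{\widehat\Gamma_n}\Theta\wedge(\alpha+\widehat\omega)=\int_{\widehat\Gamma_n}(\alpha^2-\widehat\omega^2)\le\int_X(\omega+\omega_n)^2\lesssim\Lambda^n .$$
Letting $\Lambda$ decrease to $e^{h_a(f)}$ gives both inequalities.
\end{proof}

\end{document}
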